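\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newcommand{\df}{\bfseries\boldmath}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\red}{\mathcal{R}}
\newcommand{\blue}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Tail Exponents of Stable Matching]
{Tail Exponents of the Two-Colour \\ Stable Matching of Poisson Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60G55; Secondary 60D05}
\keywords{Poisson process, stable matching, insertion tolerance, Poincar\'e
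inequality, Harris inequality}

\begin{abstract}
Let $X$ be the distance from a typical point to its partner in the stable
matching of two independent Poisson processes of equal intensity on $\R^d$.
Insertion or deletion tolerance is known to make the $d$th moment of $X$
infinite. We prove that in every dimension $d\ge3$ some moment of order less
than $d$ is infinite; for $d=3$ this holds for every order above $9/4$. We also
show that the tail of $X$ is $O(r^{-d/2})$ in all dimensions. This is the
conjectured power, and it settles the planar case, where the $\alpha$th moment
is finite precisely when $\alpha<1$. For $d\ge3$ a gap between the two bounds
remains.
\end{abstract}
\maketitle

\section{Introduction}

Let $\red$ and $\blue$ be independent Poisson processes of intensity $1$ on
$\R^d$, whose points we call red and blue. We identify a simple point process
with its support, and write $\red(S)$ for the number of its points in $S$. Let
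$\leb$ be Lebesgue measure, let $B(x,r)$ be the open Euclidean ball, and set
$\kappa:=\leb(B(0,1))$.

A {\df partial matching} is a set of disjoint red--blue pairs, called edges. It
is {\df perfect} if it covers every point. Write $\ell(z)$ for the distance
from a point $z$ to its partner, with $\ell(z)=\infty$ if there is none.
Following Gale and Shapley \cite{GS}, the matching is {\df stable} if no red
$x$ and blue $y$ satisfy
\[
\|x-y\|<\min\{\ell(x),\ell(y)\}.
\]
Almost surely $(\red,\blue)$ has exactly one stable partial matching, and it is
perfect \cite[Proposition 9]{HPPS}. The typical matching distance is a random
variable $X$, with probability measure $\P^*$ and expectation $\E^*$, defined by
\[
\P^*(X>r):=\E\#\{x\in\red\cap[0,1)^d:\ \ell(x)>r\}.
\]

Holroyd and Soo \cite[Theorem 8]{HS} proved that $\E^*X^d=\infty$ for a wide
class of pairs of independent processes, their main hypothesis being that one
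of the two is insertion-tolerant or deletion-tolerant. The Poisson case is due
to Holroyd, Pemantle, Peres and Schramm \cite[Theorem 6]{HPPS}, and to our
knowledge it has not been improved in any dimension $d\ge3$. We lower the
exponent in all of these dimensions.

\begin{theorem}[Heavy tails]\label{main}
Let $d\ge3$, and set
\[
\alpha_3:=\frac94,\qquad \alpha_4:=\frac{10}3,\qquad
\alpha_d:=d-\frac1{d+3}\quad\text{for }d\ge5.
\]
For every $\alpha>\alpha_d$ we have
$\limsup_{r\to\infty}r^\alpha\,\P^*(X>r)=\infty$, and hence
$\E^*X^\alpha=\infty$.
\end{theorem}

For the one-colour stable matching, the tail is $O(r^{-d})$
\cite[Theorem 5]{HPPS}. Theorem \ref{main} therefore shows that the two-colour
model has a different exponent in every dimension $d\ge3$. Our second result
gives bounds valid for every $r$.

\begin{theorem}[Pointwise bounds]\label{pointwise}
For all $d\ge1$ and $r>0$,
\[
\frac1{1+\kappa r^d}\ \le\ \P^*(X>r)\ \le\
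\Big(\frac{2^{d-1}}{\kappa}\Big)^{1/2}\,r^{-d/2}.
\]
\end{theorem}

The best earlier upper bound that we know of is $Cr^{-s(d)}$, where $s(d)<1$
for all $d$, and for instance $s(1)=1/2$, $s(2)=0.496\ldots$ and
$s(3)=0.449\ldots$ \cite[Theorem 6]{HPPS}. Finding the correct power for
$d\ge2$ is an open problem of \cite{HPPS}, recalled in \cite{HS}; the
conjectured answer is that $\E^*X^\alpha<\infty$ exactly when $\alpha<d/2$.
Theorem \ref{pointwise} proves finiteness throughout this range. In the plane,
every translation-invariant matching of $\red$ and $\blue$ has $\E^*X=\infty$
(see \cite{HP} and \cite[Theorem 2]{HPPS}), so the conjecture follows.

\begin{corollary}[The exponent in the plane]
Let $d=2$ and $\alpha>0$. Then $\E^*X^\alpha<\infty$ if and only if $\alpha<1$.
\end{corollary}

Our results fall short in two respects. They concern Poisson processes, and not
the whole class treated in \cite{HS}. Also, for $d\ge3$ they only place the
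critical moment in the interval $[d/2,\alpha_d]$, so the following half of the
conjecture stays open.

\begin{question}
Is $\E^*X^{d/2}=\infty$ when $d\ge3$?
\end{question}

Both theorems are proved by inserting points. An inserted point alters the
matching along one alternating path of increasing edge lengths. Consequently
the signed count of points with $\ell>r$ changes at only one location. The
Poincar\'e inequality then gives the upper bound in Theorem \ref{pointwise}.
For Theorem \ref{main} we insert about $L^{d/2}$ red points into a ball of
radius $L$, which changes the law by only a bounded amount. Their paths are
disjoint, and all of them must escape from the ball. If the tail of $X$ were
too light, most of the paths would have to contain many edges of nearly equal
length. Harris' inequality lets us bound the frequency of such coincidences as
though the red and blue points involved were independent.

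Several ingredients have precedents. Monotonicity under insertion appears in
\cite[Lemma 17]{HPPS} and in \cite{HS}. Following a single discrepancy is the
familiar tracer method for annihilating particle systems (see e.g.\
\cite{CRS}), where decay governed by the initial fluctuations goes back to
Bramson and Lebowitz \cite{BL}. For recent work on the different, online,
greedy matching, in which inequalities of Efron--Stein type also appear, see
\cite{YY}. The comparison of a surplus of order $L^{d/2}$ with what can cross a
boundary underlies \cite[Theorem 2]{HPPS}. The variable $Y$ in the proof of
Lemma \ref{clumps} is modelled on the set $H$ of \cite{HPPS,HS}. The function
$1/(1+v)$ in Theorem \ref{pointwise} is the exact tail for stable matching on
the Poisson-weighted infinite tree \cite{HMP}. Finally, the averaging in Lemma
\ref{average} is in the spirit of the Blaschke--Petkantschin formulas
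\cite{SW}.

Section \ref{basic} collects the facts about insertion that we need, and
Section \ref{secpoint} contains the proof of Theorem \ref{pointwise}. We prove
Theorem \ref{main} in Section \ref{secheavy}, apart from one estimate, needed
only for $d\ge5$, which is the subject of Section \ref{secfast}.

\section{Basic results}\label{basic}

Call a pair $(P,Q)$ of disjoint locally finite sets (red and blue) {\df
regular} if distinct pairs of points of $P\cup Q$ are at distinct distances,
and there is no infinite sequence in $P\cup Q$ whose consecutive distances
strictly decrease. A regular pair has exactly one stable partial matching
\cite[Lemma 15]{HPPS}. The pair $(\red,\blue)$ is a.s.\ regular \cite{HM}. By
insertion-tolerance and translation-invariance, it is still a.s.\ regular after
a point of either colour is added at a fixed location.

For $t\ge0$, let $U_t$ be the signed measure with mass $+1$ at each red point
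with $\ell>t$, and mass $-1$ at each blue point with $\ell>t$.

\begin{lemma}[Alternating paths]\label{paths}
Let $(P,Q)$ and $(P\cup A,Q)$ be regular, where $A$ is finite and disjoint from
$P$. Let $M$ and $M^+$ be their stable partial matchings, and mark quantities
defined from $M^+$ with a superscript $+$.
\begin{enumerate}[(i)]
\item The symmetric difference $M\triangle M^+$ consists of vertex-disjoint
paths, one starting from each point of $A$ (possibly with no edges). Edge
lengths strictly increase along each path. A finite path ends at a point that
is unmatched in $M$ or in $M^+$.
\item We have $\ell^+\ge\ell$ on $P$, and $\ell^+\le\ell$ on $Q$.
\item Let $Z_t(a)$ be the vertex reached from $a\in A$ by traversing all edges
of its path that have length at most $t$. Then
\[
U_t^+-U_t=\sum_{a\in A}\delta_{Z_t(a)},
\]
where a term is omitted if there are infinitely many such edges.
\end{enumerate}
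The same holds, with colours and signs reversed, when blue points are added.
\end{lemma}

\begin{proof}
Let $e\in M\triangle M^+$ have no endpoint in $A$. The matching that does not
contain $e$ is stable, so it has a strictly shorter edge at one of the
endpoints of $e$. That edge also lies in $M\triangle M^+$. Since all degrees in
$M\triangle M^+$ are at most two, repeating this step traces out a path with
decreasing edge lengths. By regularity the procedure stops, necessarily at an
edge that meets $A$.

Points of $A$ have degree at most one, so every component containing an edge is
a path starting in $A$. It cannot also end in $A$. If it did, its first and
last edges would be in $M^+$, so it would have an odd number of edges while
joining two red points. Hence the procedure above always leads back to the
start of the path, and the lengths increase.

Let $a=z_0,z_1,\ldots$ be one of the paths. Put $t_0:=0$ and
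$t_i:=\|z_i-z_{i-1}\|$, with $t_{i+1}:=\infty$ if $z_i$ is the last vertex.
Then $\ell^+(z_0)=t_1$, and for $i\ge1$,
\[
\big(\ell(z_i),\ell^+(z_i)\big)=
\begin{cases}
(t_i,t_{i+1}) & \text{if $i$ is even, so that $z_i$ is red;}\\
(t_{i+1},t_i) & \text{if $i$ is odd, so that $z_i$ is blue.}
\end{cases}
\]
Thus $U_t^+-U_t$ has mass $\ind[t_i\le t<t_{i+1}]$ at $z_i$. Off the paths we
have $\ell=\ell^+$, and the remaining claims follow.
\end{proof}

We will use two standard inequalities for Poisson processes. For a function $F$
of $(\red,\blue)$, let $D^{\mathrm r}_xF$ and $D^{\mathrm b}_xF$ be the changes
in $F$ caused by adding a red or a blue point at $x$. The {\df Poincar\'e
inequality} \cite[Theorem 18.7]{LP} states that, for square-integrable $F$,
\begin{equation}\label{poincare}
\var F\le\int_{\R^d}\E\big[(D^{\mathrm r}_xF)^2+(D^{\mathrm b}_xF)^2\big]\,dx .
\end{equation}
Call $F$ {\df increasing} if $D^{\mathrm r}_xF\ge0\ge D^{\mathrm b}_xF$ a.s.\
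for almost every $x$, and {\df decreasing} if $-F$ is increasing. {\df Harris'
inequality} \cite[Section 20.3]{LP} states that if $F\ge0$ is increasing and
$G\ge0$ is decreasing, then
\begin{equation}\label{harris}
\E(FG)\le\E F\;\E G.
\end{equation}
(The proof in \cite{LP}, by a covariance identity, uses monotonicity only in
this almost-everywhere sense. Integrability assumptions are removed by
truncation.) The same inequality holds for functions of $(\red,\A,\blue)$,
where $\A$ is a further independent Poisson process whose points count as red.

Let $\red_t$ and $\blue_t$ be the sets of red and blue points with $\ell>t$ in
the stable matching of $(\red,\blue)$. Each has an isometry-invariant law, and
by the symmetry between the colours each has intensity
\[
\rho(t):=\P^*(X>t).
\]
Let $\A$ be an independent Poisson process whose intensity measure is finite
and absolutely continuous (possibly zero). Write $\red_t^+$ for the set of red
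points with $\ell^+>t$ in the stable matching of $(\red\cup\A,\blue)$.

\begin{lemma}[Decoupling]\label{decouple}
Let $\blue_t'$ be a copy of $\blue_t$ that is independent of $\red_t^+$. For
all $k,l\ge1$ and every measurable
$f:(\R^d)^k\times(\R^d)^l\to[0,\infty)$,
\[
\E\sum_{\mathbf x\in(\red_t^+)^k}\ \sum_{\mathbf y\in(\blue_t)^l}
f(\mathbf x,\mathbf y)\ \le\
\E\sum_{\mathbf x\in(\red_t^+)^k}\ \sum_{\mathbf y\in(\blue'_t)^l}
f(\mathbf x,\mathbf y).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{paths} (ii), the number of tuples of $(\red_t^+)^k$ in a bounded
Borel set is increasing, and the number of tuples of $(\blue_t)^l$ in a bounded
Borel set is decreasing. So \eqref{harris} gives the claim when $f$ is the
indicator of a product of two such sets. The two sides are integrals of $f$
against locally finite measures, so the general case follows by a monotone
class argument.
\end{proof}

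\section{Pointwise bounds}\label{secpoint}

\begin{proof}[Proof of Theorem \ref{pointwise}: the upper bound]
Let $S:=B(0,r/2)$ and
\[
F:=U_r(S)=\red_r(S)-\blue_r(S).
\]
A point of $\red_r$ and a point of $\blue_r$ cannot both lie in $S$, since they
would violate stability. Therefore $|F|=\red_r(S)+\blue_r(S)$, and we have
\[
\E F=0,\qquad \E|F|=2\rho(r)\leb(S).
\]

By Lemma \ref{paths} (iii), $D_x^{\mathrm r}F=\ind[Z_r(x)\in S]$, which is read
as $0$ if $Z_r(x)$ is undefined. The law of $Z_r(x)-x$ does not depend on $x$,
so Fubini's theorem gives
\[
\int\E(D^{\mathrm r}_xF)^2\,dx=\int\P\big(x+Z_r(0)\in S\big)\,dx\le\leb(S).
\]
The same bound holds for $D^{\mathrm b}_xF$. By \eqref{poincare},
\[
2\rho(r)\leb(S)=\E|F|\le(\var F)^{1/2}\le\big(2\leb(S)\big)^{1/2}.
\]
Now substitute $\leb(S)=\kappa(r/2)^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pointwise}: the lower bound]
An edge with length in $(t,t+h]$ joins a point of $\red_t$ to a point of
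$\blue_t$. By Lemma \ref{decouple} with $\A$ empty,
\[
0\le\rho(t)-\rho(t+h)\le\rho(t)^2\,\kappa\big((t+h)^d-t^d\big).
\]
Hence $\rho$ is locally Lipschitz, and $(1/\rho)'\le\kappa d\,t^{d-1}$ a.e.\ on
the interval where $\rho>0$. Since $\rho(0)=1$, the bound holds on this
interval. By continuity, the interval is the whole of $[0,\infty)$.
\end{proof}

\section{Heavy tails}\label{secheavy}

\subsection{Inserting many points}

Suppose that Theorem \ref{main} fails for some $d\ge3$. Then there is a
constant $C_0$ such that
\begin{equation}\label{hyp}
\rho(t)\le C_0\,t^{\nu-d}\quad\text{for all }t>0,
\end{equation}
where we may take
\begin{equation}\label{nu}
0<\nu<\frac d{2(d-1)}\ \ \text{if }d=3,4,\qquad
\nu=\frac1{d+3}\ \ \text{if }d\ge5.
\end{equation}
In each case $\nu<d/4$. We assume \eqref{hyp} and \eqref{nu} from now on. The
symbol $\lesssim$ hides a constant that depends only on $d$, $\nu$, $C_0$ and
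the fixed exponents in the statement at hand.

Let $L$ be large, and let $\A$ have intensity $L^{-d/2}$ on $B(0,L)$ and zero
elsewhere, so that $\E\#\A=\kappa L^{d/2}$. The law of $(\red\cup\A,\blue)$ has
density
\begin{equation}\label{density}
\Phi:=(1+L^{-d/2})^{\red(B(0,L))}e^{-\kappa L^{d/2}},
\qquad\text{where }\E\Phi^2=e^{\kappa},
\end{equation}
with respect to that of $(\red,\blue)$. In particular both stable matchings are
perfect a.s., so the paths of Lemma \ref{paths} are all infinite. For $a\in\A$,
let $\gamma_a$ be the path from $a$, stopped at its first vertex outside
$B(0,2L)$. Its ends are more than $L$ apart. By Lemma \ref{paths} (ii),
\begin{equation}\label{ends}
\text{an edge of $\gamma_a$ longer than $t$ has its endpoints in $\red_t^+$
and $\blue_t$.}
\end{equation}

Define $s_0$ by $4e\kappa s_0^{d+1}=L$. A {\df scale} is a number
$s=2^ks_0\le L^{2/3}$, where $k\ge0$ is an integer. There are at most $2\log L$
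scales. Set
\[
L':=\frac{L}{4\log L}.
\]
We say that $a\in\A$ is
\begin{itemize}
\item {\df short}, if $\gamma_a$ has at least $L/(2s_0)$ edges of length at
most $s_0$;
\item {\df long}, if $\gamma_a$ has an edge longer than $L^{2/3}$;
\item of {\df type $s$}, for a scale $s$, if it is not long, and the edges of
$\gamma_a$ with lengths in $(s,2s]$ form a subpath whose ends are at least $L'$
apart.
\end{itemize}
Let $T_s$ be the number of points of type $s$. The corresponding subpaths are
vertex-disjoint and lie in $B(0,3L)$.

\begin{lemma}\label{extreme}
The expected number of points of $\A$ that are short or long is $o(L^{d/2})$ as
$L\to\infty$.
\end{lemma}

\begin{lemma}\label{middle}
There exists $\eta>0$ such that $\E T_s\lesssim L^{d/2-\eta}$ for all large $L$
and all scales $s$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
If $a\in\A$ were neither short, nor long, nor of any type $s$, then the ends of
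$\gamma_a$ would be at most $L/2+2L'\log L=L$ apart, which is impossible. Lemmas
\ref{extreme} and \ref{middle} therefore give $\E\#\A=o(L^{d/2})$. This
contradicts $\E\#\A=\kappa L^{d/2}$, and proves the first assertion. The second
follows by Markov's inequality.
\end{proof}

\subsection{Clumps}

We first show that \eqref{hyp} controls higher moments as well. The reason is
that a large clump of red points meets too few blue points to be used up
quickly.

\begin{lemma}\label{clumps}
Let $1\le s\le r$ and $z\in\R^d$. Let $N$ be the maximum of $\red_s(B(x,s))$
over $x\in B(z,r)$. Then
\[
\E N^p\lesssim r^{\nu p}\qquad\text{for }0<p<d/\nu.
\]
The same holds with $\blue_s$ in place of $\red_s$. It holds with $\red_s^+$ in
place of $\red_s$ provided that $2p<d/\nu$.
\end{lemma}

\begin{proof}
Let $S:=B(0,s)$, let $k>0$, and let $E$ be the event that $\red_s(S)\ge k$. We
claim that
\begin{equation}\label{tail}
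\P(E)\lesssim s^dk^{-d/\nu}.
\end{equation}
For $t>0$, put
\[
Y:=\#\{y\in\blue\cap B(0,2t):\ \ell(y)>\|y\|/2\}.
\]
By \eqref{hyp} we have $\E Y=\int_{B(0,2t)}\rho(\|y\|/2)\,dy\le C_1t^\nu$ for a
constant $C_1$. Choose $t$ so that $C_1t^\nu=k/2$. If $t<s$ then \eqref{tail}
is trivial, so assume that $t\ge s$.

Suppose that $x\in\red_s\cap S$ has $\ell(x)\le t$. Its partner $y$ satisfies
$\|y\|<2t$ and $\ell(y)>\max\{s,\|y\|-s\}\ge\|y\|/2$, so it is counted by $Y$.
Thus $\red_t(S)\ge(k-Y)\ind_E$. By Lemma \ref{paths} (ii), $\ind_E$ is
increasing and $Y$ is decreasing, so \eqref{harris} gives
\[
\kappa s^d\rho(t)=\E\red_t(S)\ge(k-\E Y)\,\P(E)\ge\tfrac12k\,\P(E).
\]
Now \eqref{tail} follows from \eqref{hyp} and the choice of $t$.

Cover $B(z,2r)$ by $O((r/s)^d)$ balls of radius $s$, in such a way that any
ball of radius $s$ meets $O(1)$ of them. A union bound gives
$\P(N\ge k)\lesssim r^dk^{-d/\nu}$, and integrating gives the moment bound. The
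statement for $\blue_s$ follows by symmetry, and that for $\red_s^+$ follows
from \eqref{density} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{extreme}]
Let $k:=\lceil L/(2s_0)\rceil$. A short point starts a sequence of $k$ further
distinct points, alternately in $\blue$ and $\red$, whose consecutive distances
increase and are at most $s_0$. By the multivariate Mecke equation
\cite[Theorem 4.4]{LP}, the expected number of such sequences is
\[
\E\#\A\cdot\frac{(\kappa s_0^d)^k}{k!}\le
\E\#\A\cdot\Big(\frac{2e\kappa s_0^{d+1}}{L}\Big)^k=2^{-k}\,\E\#\A
=o(L^{d/2}).
\]

Let $t:=L^{2/3}$. By \eqref{ends}, the path of a long point contains a point of
$\red_t^+\cup\blue_t$ in $B(0,2L)$. The paths are disjoint, so by Lemma
\ref{clumps} the expected number of long points is
$O((L/t)^dt^\nu)=O(L^{d/3+2\nu/3})$. This is $o(L^{d/2})$ because $\nu<d/4$.
\end{proof}

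\subsection{Dimensions 3 and 4}

\begin{proof}[Proof of Lemma \ref{middle} ($d=3,4$)]
Write $K:=L/s$. We bound $\E T_s$ in two ways.

The subpath belonging to a point of type $s$ has at least $L'/(2s)$ edges. By
\eqref{ends} it contains at least $L'/(4s)$ points of $\blue_s\cap B(0,3L)$.
Hence
\begin{equation}\label{first}
\E T_s\lesssim\frac{s}{L'}\,L^d\rho(s)\lesssim s^\nu K^{d-1}\log L.
\end{equation}

For the second bound, put $\delta:=16s/L'$. Divide the subpath into consecutive
red--blue--red steps $(x,y,x')$, leaving over at most one edge at each end.
Call a step tied if $\|x'-y\|-\|x-y\|\le\delta s$. The lengths increase within
$(s,2s]$, so at most $1/\delta$ steps are not tied, and together these move the
path by at most $4s/\delta=L'/4$. The leftover edges move it by at most
$4s\le L'/4$. Therefore the sum of $\|x-x'\|$ over the tied steps is at least
$L'/2$. It follows that
\[
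\tfrac12L'\,T_s\le\sum_{(x,x',y)}\|x-x'\|,
\]
where the sum is over $x,x'\in\red_s^+$ and $y\in\blue_s$ such that
$x\in B(0,3L)$, both $x$ and $x'$ are within $2s$ of $y$, and
\[
\big|\,\|x-y\|^2-\|x'-y\|^2\big|\le4\delta s^2.
\]
Given $x\ne x'$, the last condition confines $y$ to a slab of width
$4\delta s^2/\|x-x'\|$. So the permitted $y$ fill a volume
$O(\delta s^{d+1}/\|x-x'\|)$. By Lemma \ref{decouple},
\[
L'\,\E T_s\lesssim\delta s^{d+1}\rho(s)\;
\E\#\big\{(x,x')\in(\red_s^+)^2:\ x\in B(0,3L),\ \|x-x'\|\le4s\big\}.
\]
Since $4<d/\nu$, Lemma \ref{clumps} bounds the last expectation by
$O(K^ds^{2\nu})$. Thus
\begin{equation}\label{second}
\E T_s\lesssim s^{3\nu}K^{d-2}(\log L)^2.
\end{equation}

Take the geometric mean of \eqref{first} and \eqref{second} with weights
$2-d/2$ and $d/2-1$ respectively. This gives
\[
\E T_s\lesssim s^{\nu(d-1)}K^{d/2}(\log L)^2
=L^{d/2}\,s^{\nu(d-1)-d/2}(\log L)^2.
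\]
The power of $s$ is negative by \eqref{nu}, and $s\ge s_0\gtrsim L^{1/(d+1)}$.
\end{proof}

\subsection{Dimensions 5 and higher}

Here a single near-tie is not rare enough, and we use $d$ of them at once.
Given sets $P,Q\subset\R^d$ and $m\ge6$, call $x\in P$ {\df $m$-fast} for
$(P,Q)$ if it starts a self-avoiding path with the following properties. The
vertices lie alternately in $P$ and $Q$; the edge lengths are at most $2$ and
differ from one another by at most $1/m$; and the last vertex is at distance at
least $m$ from $x$.

\begin{proposition}[Fast points are rare]\label{fast}
Let $d\ge5$ and fix $\theta\in(0,1)$. For all $s\ge1$ and $m\ge6$, the expected
number of $m$-fast points for $(s^{-1}\red_s^+,s^{-1}\blue_s)$ in any given
ball of radius $1$ is
\[
O\big((ms)^{\nu(3d+2)}\,m^{-\theta d}\big).
\]
\end{proposition}

\begin{proof}[Proof of Lemma \ref{middle} ($d\ge5$)]
Let $K:=L/s$ and $m:=\lfloor(L'/(7s))^{1/2}\rfloor$. Since
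$s_0\le s\le L^{2/3}$, for large $L$ we have
\begin{equation}\label{mrange}
m\ge6,\qquad K\lesssim m^2\log L,\qquad m\lesssim s^{d/2}.
\end{equation}

Scale space by $s^{-1}$. The subpath belonging to a point of type $s$ now has
edge lengths in $(1,2]$, and its ends are at least $7m^2$ apart. Divide $(1,2]$
into $m$ equal intervals, and cut the subpath accordingly into at most $m$
pieces. In a piece whose ends are $D$ apart, at least $(D-m-2)/4$ red vertices
are at distance at least $m$ from the final vertex, because consecutive red
vertices are at most $4$ apart. By \eqref{ends}, each of them is $m$-fast for
$(s^{-1}\red_s^+,s^{-1}\blue_s)$. So the subpath contains at least
$(7m^2-m(m+2))/4\ge m^2$ fast points, all in $B(0,3K)$.

Let $b:=\nu(3d+2)=(3d+2)/(d+3)$, and note that $b>2$. By Proposition
\ref{fast}, \eqref{mrange} and the identity $K^{d/2}=L^{d/2}s^{-d/2}$,
\begin{align*}
\E T_s&\lesssim m^{-2}K^d(ms)^bm^{-\theta d}\\
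&\lesssim L^{d/2}(\log L)^{d/2}\,s^{b-d/2}\,m^{b-2+(1-\theta)d}
\ \lesssim\ L^{d/2}(\log L)^{d/2}\,s^{-\beta},
\end{align*}
where
\[
\beta:=\frac{3d-b(d+2)}2-\frac{(1-\theta)d^2}2
=\frac{d-4}{2(d+3)}-\frac{(1-\theta)d^2}2 .
\]
Choose $\theta$ close enough to $1$ that $\beta>0$, and use
$s\gtrsim L^{1/(d+1)}$.
\end{proof}

\section{Fast paths}\label{secfast}

In this section we prove Proposition \ref{fast}. Lemma \ref{decouple} applies
to sums over tuples of points, so we first bound the indicator of a fast path
by such a sum. We then average the sum over all rigid motions of the blue
points.

For linear subspaces $V,W$ of $\R^d$, write $\pi_V$ for orthogonal projection.
Let $J(V,W)\in[0,1]$ be the $(\dim V+\dim W)$-dimensional volume of the
parallelepiped spanned by an orthonormal basis of $V$ together with one of $W$.
It equals $1$ if either subspace is trivial. Computing the volume as base times
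height shows that, for a unit vector $e$,
\begin{align}
J(V+\R e,W)&=J(V,W)\,\dist(e,V+W)&&\text{if }e\perp V,\label{height}\\
J(V,W)&\le\dist(e,W)&&\text{if }e\in V.\label{angle}
\end{align}

Let $P$ and $Q$ be locally finite sets, each containing the origin. We think of
the blue points as placed at $a+OQ$, where $a\in\R^d$ and $O$ is an orthogonal
map. A {\df witness} is a quadruple $(x,y,x',y')\in P\times Q\times P\times Q$
in which exactly one of $x'-x$ and $y'-y$ is nonzero. The nonzero vector $u$ is
its {\df direction}, and we require that $\|u\|\le4$ and $\|x\|,\|y\|\le2m$.
The witness is red if $x'\ne x$, and blue otherwise.

Let $w$ be a sequence of $j$ witnesses $(x_i,y_i,x_i',y_i')$ with directions
$u_i$. Let $V_i$ and $W_i$ be the spans of the directions of the red and the
blue witnesses among the first $i$. Set
\[
\sigma_i:=\begin{cases}\dist(u_i,V_{i-1})&\text{if witness $i$ is red},\\
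\dist(u_i,W_{i-1})&\text{if witness $i$ is blue}.\end{cases}
\]
The {\df weight} of $w$ is $\sigma(w):=\sigma_1\cdots\sigma_j$. We say that $w$
is
\begin{itemize}
\item {\df admissible}, if for all $i$ we have $\sigma_i>0$,
$\dist(x_i,V_{i-1})\le1$ and $\dist(y_i,W_{i-1})\le1$;
\item {\df close} for $O$, if
$\|\pi_{V_{i-1}}x_i-O\pi_{W_{i-1}}y_i\|\le6$ for all $i$;
\item {\df tied} for $(O,a)$, if
$\big|\,\|x_i-Oy_i-a\|^2-\|x_i'-Oy_i'-a\|^2\big|\le4/m$ for all $i$;
\item {\df final} for $O$, if $j=d$ or $J(V_j,OW_j)\le12/m$.
\end{itemize}
Let $\W_j$ be the finite set of admissible sequences of length $j$; thus $\W_0$
contains only the empty sequence, of weight $1$. Define
\[
\Gamma(P,Q;O,a):=\sum_{j=0}^d\ \sum_{w\in\W_j}\sigma(w)\,
\ind[w\text{ is close, tied and final}].
\]
Observe that $\Gamma(P,Q;O,a)=\Gamma(P,OQ;I,a)$, where $I$ is the identity.

\begin{lemma}[Witnesses]\label{cover}
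If the origin is $m$-fast for $(P,a+Q)$, by a path whose second vertex is $a$,
then $\Gamma(P,Q;I,a)\ge1$.
\end{lemma}

For a locally finite set $P$, let $n(P)$ be the largest number of points of
$P\cap B(0,3m)$ in a ball of radius $1$.

\begin{lemma}[Averaging]\label{average}
Fix $\theta\in(0,1)$, and let $O$ have Haar distribution on the orthogonal
group. Then
\[
\int_{\|a\|\le2}\E\,\Gamma(P,Q;O,a)\,da\ \lesssim\
m^{-\theta d}\big(n(P)^{3d}+n(Q)^{3d}\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{fast}]
Let $P:=s^{-1}\red_s^+$ and $Q:=s^{-1}\blue_s$, and let $S$ be a ball of radius
$1$. By Lemma \ref{cover}, the number of $m$-fast points in $S$ is at most
\begin{equation}\label{sum}
\sum_{x\in P\cap S}\ \sum_{y\in Q:\,\|y-x\|\le2}\Gamma(P-x,Q-y;I,y-x).
\end{equation}
For each length $j$, the contribution to \eqref{sum} is the sum of a fixed
nonnegative function over tuples of points of $P$ and $Q$. By Lemma
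\ref{decouple}, in bounding the expectation we may therefore take $P$ and $Q$
to be independent.

Let $\lambda$ be the intensity of $Q$, and let $Q^*$ be its Palm version, taken
independent of $P$. The law of $Q^*$ is invariant under orthogonal maps. By the
refined Campbell theorem and Lemma \ref{average}, the conditional expectation
of the inner sum in \eqref{sum} given $P$ is
\begin{multline*}
\lambda\int_{\|a\|\le2}\E\big[\Gamma(P-x,Q^*;O,a)\bigm|P\big]\,da\\
\lesssim m^{-\theta d}\big(\lambda\,n(P-x)^{3d}+\lambda\,\E\,n(Q^*)^{3d}\big).
\end{multline*}
Let $N_P$ and $N_Q$ be the largest numbers of points of $P$ and of $Q$ in a
unit ball whose centre is at distance less than $4m$ from that of $S$. Then
$P(S)\le N_P$, and $n(P-x)\le N_P$ for $x\in S$. Also $\lambda\lesssim\E N_Q$,
and
\[
\lambda\,\E\,n(Q^*)^{3d}=\frac1\kappa\,\E\sum_{y\in Q\cap S}n(Q-y)^{3d}
\lesssim\E N_Q^{3d+1}.
\]
Hence the expectation of \eqref{sum} is at most a constant times
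\[
m^{-\theta d}\big(\E N_P^{3d+1}\,\E N_Q+\E N_P\,\E N_Q^{3d+1}\big).
\]
Since $2(3d+1)<d(d+3)=d/\nu$, Lemma \ref{clumps} with $r=4ms$ completes the
proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cover}]
Stop the path at its first vertex of norm at least $m$, and write it as
\[
z_0,\ a+z_1,\ z_2,\ a+z_3,\ \ldots
\]
Here $z_0=z_1=0$, and $z_k$ lies in $P$ for even $k$ and in $Q$ for odd $k$.
Since $\|a\|\le2$, we have $\|z_k\|\le m+4\le2m$ and $\|z_k-z_{k-1}\|\le4$. For
each $k\ge2$ the path provides a witness with direction $z_k-z_{k-2}$, namely
\[
w^{(k)}:=\begin{cases}(z_{k-2},z_{k-1},z_k,z_{k-1})&\text{for even }k,\\
(z_{k-1},z_{k-2},z_{k-1},z_k)&\text{for odd }k.\end{cases}
\]
Every sequence of these witnesses is tied for $(I,a)$. Call such a sequence
good if it is also admissible and close for $I$. The empty sequence is good,
and has weight $1$. Sequences of length $d$ are final. So it suffices to show
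that a good sequence $w$ of length $j<d$ either is final, or has good
extensions of length $j+1$ whose total weight is at least $\sigma(w)$.

Call the index $k$ stray if $z_k$ is at distance greater than $1$ from $V_j$
(for even $k$) or from $W_j$ (for odd $k$). Suppose that neither of two
consecutive indices is stray, and let $x\in P$ and $y\in Q$ be the
corresponding points. Then
\begin{equation}\label{six}
\|\pi_{V_j}x-\pi_{W_j}y\|\le\|x-y\|+2\le6 .
\end{equation}

If no index is stray, apply \eqref{six} to the last two. There
$\|x\|\ge m-2$, so $\|\pi_{V_j}x\|\ge m-3$. By \eqref{angle},
$J(V_j,W_j)\le6/(m-3)\le12/m$, and $w$ is final.

Otherwise let $\tau\ge2$ be the first stray index. Let $G$ be $V_j$ if $\tau$
is even, and $W_j$ if it is odd. Consider the indices $k$ with $2\le k\le\tau$
that have the same parity as $\tau$. Appending $w^{(k)}$ to $w$ multiplies the
weight by $\dist(z_k-z_{k-2},G)$. If this factor is positive then the extension
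is good, by \eqref{six} and the fact that $k-2$ and $k-1$ are not stray. The
extensions are distinct because the path is self-avoiding. Since $z_0=z_1=0$,
the factors add up to at least $\dist(z_\tau,G)>1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{average}]
Write $n:=\max\{n(P),n(Q)\}$ and $J_j:=J(V_j,OW_j)$.

First fix $w\in\W_j$ and $O$, and integrate over $a$. If $w$ is tied, then the
inner product of $a$ with $u_i$ (for a red witness) or with $Ou_i$ (for a blue
one) lies in an interval of length $4/m$ that does not depend on $a$. These $j$
vectors span a parallelepiped of volume $\sigma(w)J_j$. So the set of $a$ with
$\|a\|\le2$ for which $w$ is tied has measure at most a constant times
\[
\min\Big\{1,\frac{m^{-j}}{\sigma(w)J_j}\Big\}
\le\Big(\frac{m^{-j}}{\sigma(w)J_j}\Big)^{\theta}.
\]
Moreover, the indicator that $w$ is final is at most
$(12/(mJ_j))^{\theta(d-j)}$. We have $\sigma(w)\le4^d$, $J_j\le1$ and
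$\theta(d-j+1)\le d-j+\theta$. Hence the integral in the lemma is at most a
constant times $m^{-\theta d}(A_0+\cdots+A_d)$, where
\[
A_j:=\sum_{w\in\W_j}\E\Big(\ind[w\text{ is close}]\,J_j^{-(d-j+\theta)}\Big).
\]
Since $A_0=1$, it remains to show that
\begin{equation}\label{recursion}
A_j\lesssim n^3A_{j-1}\qquad\text{for }1\le j\le d.
\end{equation}

Fix $w\in\W_j$, and write $V:=V_{j-1}$ and $W:=W_{j-1}$. Suppose that the last
witness is red, and let $e$ be a unit vector in $V_j$ orthogonal to $V$. Let
$H$ be independent of $O$, with Haar distribution on the group of orthogonal
maps that fix $V$ pointwise. Then $HO$ has the same law as $O$. Replacing $O$
by $HO$ affects neither $J_{j-1}$ nor whether $w$ is close, while by
\eqref{height} it turns $J_j$ into
\[
J_{j-1}\,\dist(H^{-1}e,V+OW).
\]
Given $O$, the vector $H^{-1}e$ is uniform on the unit sphere of $V^\perp$. The
distance above is the length of its projection onto $(V+OW)^\perp$, a subspace
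of $V^\perp$ of dimension at least $d-j+1$. The probability that this length is
below $\varepsilon$ is $O(\varepsilon^{d-j+1})$, so its negative moment of
order $d-j+\theta$ is bounded. If the last witness is blue, the same argument
applies with $OH$ in place of $HO$, where now $H$ fixes $W$ pointwise.
Therefore
\begin{equation}\label{lastangle}
A_j\lesssim\sum_{w\in\W_j}
\E\Big(\ind[w\text{ is close}]\,J_{j-1}^{-(d-j+\theta)}\Big).
\end{equation}

Now fix $O$ and the first $j-1$ witnesses, and count the choices for the last
witness that make $w$ admissible and close. We may assume that $J_{j-1}>0$, as
this holds for almost every $O$. The linear map $(v,v')\mapsto v-Ov'$ from
$V\times W$ to $\R^d$ has norm at most $2$, and multiplies
$(j-1)$-dimensional volume by $J_{j-1}$. So the $1$-neighbourhood in
$V\times W$ of the set
\[
\{(v,v')\in V\times W:\ \|v-Ov'\|\le6\}
\]
has volume $O(1/J_{j-1})$, and the set itself can be covered by $O(1/J_{j-1})$
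unit balls. One of these balls contains $(\pi_Vx_j,\pi_Wy_j)$. Given that ball,
admissibility confines each of $x_j$ and $y_j$ to a ball of radius $2$, and the
third point of the witness is within distance $4$ of one of them. All three
points lie in $B(0,3m)$. Hence there are $O(n^3/J_{j-1})$ choices. Substituting
into \eqref{lastangle} raises the power of $1/J_{j-1}$ to $d-(j-1)+\theta$,
which gives \eqref{recursion}.
\end{proof}

\end{document}
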